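\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\op}[1]{\textup{\textsc{#1}}}
\newcommand{\vis}{\operatorname{vis}}

\begin{document}

\title{Explicit Dynamic Planar Convex Hull}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the convex hull of $n$ points in the plane can be maintained explicitly, as a search tree of height $O(\log n)$ over its vertices, in amortized $O(\log n)$ time per insertion and deletion. The data structure is deterministic and uses $O(n)$ space. The best previous update time for an explicit hull was the $O(\log^2 n)$ of Overmars and van Leeuwen from 1981. Brodal and Jacob reached the optimal amortized $O(\log n)$ with an implicit representation that supports extreme point, tangent and neighbor queries. With the same update time, we also find the hull edges crossed by a line in $O(\log n)$ time and report $k$ consecutive hull vertices in $O(k+\log n)$ time. This answers two questions they left open. The area of the hull and its number of vertices are available in constant time.

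\smallskip\noindent
\textbf{Keywords:} dynamic convex hull, lower envelope, data structure, amortized analysis, finger search
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a set of points in the plane that changes by insertions and deletions. One update can replace almost all vertices of the convex hull of $S$, so it is too expensive to list the changes. There are two ways around this. An \emph{explicit} data structure keeps the hull vertices in a search tree and reuses large parts of earlier trees. An \emph{implicit} one answers certain queries without ever holding the hull.

The fastest known structures are implicit. They are at their best on \emph{decomposable} queries, such as extreme points and tangents, where the answer for a union follows from the answers for its parts. The hull edges crossed by a line, the number of hull vertices and the area are not of this kind.

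Our main result is that an explicit hull costs asymptotically no more than an implicit one. A \emph{hull tree} of $S$ is a binary tree whose leaves are the vertices of the convex hull in cyclic order. Every internal node has two children and stores the first and the last leaf below it.

\begin{theorem}\label{thm:main}
There is a deterministic data structure that maintains a planar point set under insertions and deletions in amortized $O(\log n)$ time per operation and $O(n)$ space, and that provides a hull tree of height $O(\log n)$ after every operation. Here $n$ is the current number of points.
\end{theorem}

\begin{corollary}\label{cor:queries}
With the update time and space of Theorem~\ref{thm:main}, the following worst-case query times are achieved.
\begin{enumerate}
\item[(a)] Extreme points, tangents, point containment and the hull edges crossed by a line take $O(\log n)$ time. So does the bridge between the upper hulls of two such sets, of total size $n$, that are separated by a vertical line.
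\item[(b)] Reporting $k$ consecutive hull vertices takes $O(k+\log n)$ time.
\item[(c)] The number of hull vertices and the area of the hull take $O(1)$ time.
\end{enumerate}
\end{corollary}

The update time is optimal. On the algebraic real RAM, insertions need amortized $\Omega(\log n)$ time if extreme point queries take $O(n^{1-\varepsilon})$ time \cite[Theorem~2]{BJ}.

\subsection{Previous Work}

Overmars and van Leeuwen \cite{OvL} maintain an explicit hull in worst-case $O(\log^2 n)$ time per update. This has remained the best bound for the explicit problem, even with amortization; see \cite{HRR} for a recent account. Faster solutions are known for restricted updates: insertions only \cite{Pre}, deletions only \cite{HS92}, and updates at the ends of a monotone or simple path \cite{Wang,BBW}. Hershberger and Suri \cite{HS96} give an implicit solution for update sequences known in advance.

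For arbitrary updates, Chan \cite{Chan01} gave an implicit structure with amortized $O(\log^{1+\varepsilon}n)$ updates and $O(\log n)$ extreme point and tangent queries. The update time was lowered to $O(\log n\log\log n)$ in \cite{BJ00,KTT}, and then to $O(\log n)$ by Brodal and Jacob \cite[Theorem~1]{BJ}. Their structure needs $O(k\log n)$ time to report $k$ consecutive vertices.

For the edges crossed by a line, Chan first obtained query and amortized update time $O(\log^{3/2}n)$ \cite{Chan01}. Using randomization he improved both to $2^{O(\sqrt{\log\log n\log\log\log n})}\log n$ \cite{Chan12}. Brodal and Jacob \cite[Section~12]{BJ} ask whether this query can be supported in $O(\log n)$ time, and reporting in $O(k+\log n)$ time. Corollary~\ref{cor:queries} gives both. Like theirs, our update bound is amortized, so \cite{OvL} remains the best worst-case bound.

\subsection{Relation to Previous Work}

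As in \cite{Chan01,BJ}, we divide the input into deletion-only blocks by the logarithmic method \cite{BS}. The individual blocks are stored in the Join-Delete structure of \cite{BJ}, which we use as a black box. From \cite{BJ} we also take three ideas: a \emph{merger} that combines two hulls in amortized constant time per element, postponing a deletion until the element appears on a hull, and finger searches that can be suspended.

The difference lies in how the blocks are combined. We use neither an interval tree nor bootstrapping. Instead we merge each block with the hull of \emph{all} older points. For a block of size $2^j$ we can only afford $O(2^j)$ time, whereas the older hull may be far larger. The merger therefore sees a coarse version of that hull with $O(2^j)$ pieces, refined on demand. The key observation is that during $2^j$ updates only $O(2^j)$ old points are ever tangent points of an updated point (Lemma~\ref{lem:few}). This bounds the refinements requested by all smaller blocks together. Passing a constant fraction of each level on to the next is borrowed from fractional cascading \cite{CG} and lookahead arrays \cite{COLA}. Contracting old data to the size of a batch of updates is familiar from offline algorithms \cite{Epp}.

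We also need a new merger, because we must modify hidden parts of a hull, which the merger of \cite{BJ} does not permit. Ours is also much shorter. It repairs its certificate locally, much as conflict lists are updated in \cite{CS}. Its searches are paid for by counting pairs of segments, in place of the splitting potential of \cite{HMRT,BJ}.

\subsection{Structure of the Article}

Section~\ref{sec:spec} fixes the setting and passes to lower envelopes. Section~\ref{sec:overall} states the performance of the components, derives Theorem~\ref{thm:main}, and describes the tree that combines the blocks. Sections~\ref{sec:geom}--\ref{sec:replace} construct the merger. Section~\ref{sec:open} lists open problems.

\section{Problem Specification}\label{sec:spec}

\subsection{Problem Definition}

The set $S$ is initially empty and is changed by $\op{Insert}(p)$ and $\op{Delete}(p)$. Each operation returns the root of a hull tree, which stays valid until the next operation.

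Our trees are ropes \cite{BAP}. A \emph{rope} for a nonempty sequence is a binary tree with the sequence at its leaves, in which every internal node has two children and stores its first and last leaf. Rope nodes are never modified, so they can be shared. Two ropes are concatenated in $O(1)$ time by creating a new root. A rope for a contiguous subsequence is obtained by copying two paths, in time proportional to the height and without increasing the height.

\subsection{Computational Model}

We work on the real RAM, as in \cite{BJ}. Every geometric test is the sign of a constant degree polynomial in the input coordinates. Our arguments need no general position assumption. For the cited Theorem~\ref{thm:jd}, degenerate input is treated in \cite[Section~10]{BJ}.

\subsection{Duality}\label{sec:dual}

Map the point $(a,b)$ to the line $x\mapsto ax+b(1-x)$. For a set $U$ of lines, the \emph{envelope} $E(U)$ is their pointwise minimum on $[0,1]$, with $E(\emptyset)=+\infty$. A line of $U$ is \emph{on} $E(U)$ if it coincides with $E(U)$ on an interval of positive length. These lines appear from left to right with strictly decreasing slopes. Consecutive ones are \emph{neighbors}.

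The line of a point is on the envelope exactly if the point is the unique minimizer of the scalar product with $(x,1-x)$ for some interval of values $x$. So the envelope lists the hull vertices of the lower left quarter of the hull, in order. The other three quarters are obtained by reflecting the input in the axes. Consecutive quarters overlap at most in an end vertex. Hence ropes of height $O(\log n)$ for the four envelopes yield a hull tree of height $O(\log n)$ in $O(\log n)$ time. From now on we maintain a single envelope.

\begin{lemma}\label{lem:subset}
Let $p,q\in U'\subseteq U$. If $p$ is on $E(U)$, then $p$ is on $E(U')$. If $p$ and $q$ are neighbors on $E(U)$, then they are neighbors on $E(U')$.
\end{lemma}
\begin{proof}
We have $E(U)\le E(U')\le\min(p,q)$. So $E(U')$ equals $p$ wherever $E(U)$ does, and likewise for $q$.
\end{proof}

\section{Overall Data Structure}\label{sec:overall}

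\subsection{Merger Data Structure}\label{sec:interface}

A \emph{chain} is a concave piecewise linear function on $[0,1]$, given as the list of its maximal segments. The \emph{range} of a segment is its projection to the $x$-axis. For a segment $s$ we write $s(x)$ for the value of its supporting line, also outside its range. A \emph{run} is a nonempty sequence of consecutive elements of a list. The \emph{chord} of a run of segments joins its two end vertices. It lies on or below the run.

For a segment $c$ and a set $\Gamma$ of segments, let
\[
\vis(c,\Gamma)=\{x \text{ in the interior of the range of } c \;:\; c(x)<g(x)\text{ for all } g\in\Gamma\}.
\]
A chain $B$ is the minimum of its supporting lines, so $\vis(c,B)$ is the open interval where $c$ is strictly below $B$. A \emph{guard set} of $c$ in $B$ is an inclusion-minimal set $\Gamma\subseteq B$ with $\vis(c,\Gamma)=\vis(c,B)$. Each $g$ restricts $x$ to a prefix or a suffix of the range, so there are at most two guards. By minimality, each guard is on or below $c$ at some interior point of the range of $c$.

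A \emph{merger} stores two chains $A$ and $B$ such that no segment of one is collinear with a segment of the other. A segment $s$ of $A$ is \emph{visible} if $\vis(s,B)\neq\emptyset$ and \emph{hidden} otherwise, and symmetrically for $B$. The visible segments are those that contribute to $\min(A,B)$, where they appear in order of slope. The operations are as follows.

\begin{itemize}
\item $\op{Create}(A,B)$ reports all visible segments.
\item $\op{Replace}_B(R,L)$ takes a run $R$ of at most three segments of $B$, at least one of them visible, and a list $L$ of new segments with the same total range. Substituting $L$ for $R$ must give a chain $B'\ge B$. The operation reports the visible segments of $L$ and the segments of $A$ that become visible. $\op{Replace}_A$ is symmetric.
\end{itemize}

Reports are sorted by slope. Every visible segment has a current guard set, which can be read in $O(1)$ time. Since chains only rise, the set on which a segment is visible only grows.

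\begin{theorem}\label{thm:merger}
There is a merger that executes \op{Create} and any sequence of \op{Replace} operations in total time and space $O(N)$, where $N$ is the total number of segments passed to it.
\end{theorem}

The proof is in Sections~\ref{sec:geom}--\ref{sec:replace}. We also allow a chain to be $+\infty$, either from the start or because its only segment is replaced by nothing. From then on all segments of the other chain are visible with empty guard sets. One scan handles this case, and we do not mention it again.

\subsection{Join-Delete Data Structure}

We use the following result in its dual form. In its statement, envelopes are taken over all of $\mathbb R$.

\begin{theorem}[{Brodal and Jacob \cite[Theorem~5]{BJ}}]\label{thm:jd}
A collection of sets of lines can be maintained under the following operations. $\op{MakeSet}$ creates a singleton set in $O(1)$ time. $\op{Join}(S_1,S_2)$ replaces two nonempty sets by their union and returns the sorted list of lines on its lower envelope, in amortized $O(|S_1|+|S_2|)$ time. Deleting a line returns the sorted list $L$ of lines that replace it on the lower envelope of its set, in amortized $O(1+|L|)$ time. The space is linear in the number of $\op{MakeSet}$ operations.
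\end{theorem}

We keep each of these envelopes in a linked list. Its restriction to $[0,1]$, and the changes to that restriction, are then available within the same bounds.

\subsection{Global Rebuilding and Postponed Deletions}

It suffices to support a bounded number of operations, and to remove only lines that are on the envelope.

\begin{theorem}\label{thm:core}
For every $H\ge1$ there is a data structure for an initially empty set $U$ of lines that supports $\op{Add}(p)$, and $\op{Remove}(p)$ for $p$ on $E(U)$. Any sequence of fewer than $2^H$ such operations takes $O(H2^H)$ time and $O(2^H)$ space. After each of them, a rope of height $O(H)$ for the lines on $E(U)$ is available. In addition, in $O(H)$ time one can mark or unmark a line, or find a marked line on $E(U)$ if there is one.
\end{theorem}

We prove this in Sections~\ref{sec:log} and~\ref{sec:tree}, after deriving the main results from it.

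\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use global rebuilding \cite{Ove}. A phase that starts with $n_0$ points lasts for $\lfloor n_0/2\rfloor+1$ updates. At its start we take the least $H$ with $2^H>2n_0+1$ and add the $n_0$ lines to a new structure of Theorem~\ref{thm:core}. A balanced search tree locates the record of a given line.

A deletion marks the line. An insertion adds the line, or unmarks it if it is still present. After each update we remove marked lines from $E(U)$ until there are none on it. Then $E(U)$ is the envelope of the unmarked lines, and Section~\ref{sec:dual} gives the hull tree.

Each \op{Remove} corresponds to a different deletion of the phase. So there are at most $2n_0+1$ calls to \op{Add} and \op{Remove}, and the phase takes $O(H2^H)$ time. We charge this to the preceding phase, which had at least $n_0/3$ updates. The first phase takes constant time. Since $n+1=\Theta(n_0+1)$ throughout both phases, the time and space bounds follow.
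\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:queries}]
An internal node of the hull tree represents the edge from the last leaf of its left child to the first leaf of its right child. A descent is thus a binary search among the hull edges, and the standard searches on a convex polygon apply. For example, the two vertices that are extreme orthogonally to a query line cut the hull into two parts. Along each part the signed distance to the line is monotone, so one descent per part finds the crossed edges. The bridge is found by the simultaneous search of \cite{OvL}, each step of which descends in at least one of the two trees. This proves (a).

A run of $k$ leaves is covered by $O(\log n)$ subtrees. They have fewer than $2k$ nodes in total, because every internal node has two children. This proves (b). For (c), every rope node also stores its number of leaves and the sum of $\det(p,p')$ over consecutive points $p,p'$ below it. Both values are computed in $O(1)$ time when the node is created.
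\end{proof}

\subsection{Logarithmic Method}\label{sec:log}

A clock $t$ counts the completed \op{Add} and \op{Remove} operations. For $0\le j\le H$, let $t_j$ be the largest multiple of $2^j$ that is at most $t$. Let $U_j$ consist of the lines of $U$ that were added by the first $t_j$ operations. (A line that is removed and added again counts as a new line.) Between operations we have $U=U_0\supseteq U_1\supseteq\dots\supseteq U_H=\emptyset$. The \emph{block} $B_j=U_j\setminus U_{j+1}$ has at most $2^j$ lines. Writing $E_j=E(U_j)$, we have
\[
E_j=\min\bigl(E_{j+1},E(B_j)\bigr).
\]

An operation first adds or removes its line and then advances the clock. Suppose $2^k$ is the largest power of two dividing the new value of $t$. Then $t_0,\dots,t_k$ jump to $t$. The block $B_k$, which was empty, receives $B_0,\dots,B_{k-1}$ and the new line, if any.

The blocks are stored by Theorem~\ref{thm:jd}. Joining them in order of increasing index takes $O(2^k)$ time. All later deletions from $B_k$ also take $O(2^k)$ time together, since each line enters the envelope of this block at most once. So the blocks cost $O(H2^H)$ time and $O(2^H)$ space in total.

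An \emph{epoch of level $j$} is a period in which $t_j$ is constant. For $j<H$ it is contained in an epoch of level $j+1$. During the epoch $U_j$ only loses lines. At most $2^j$ lines are added or removed in it, and we call these lines \emph{active}.

\begin{lemma}\label{lem:few}
In an epoch of level $j$, there are at most $3\cdot2^j$ lines $b$ such that at some moment $b\in U_j$ and $b$ is a neighbor of an active line $q$ on $E(U_j\cup\{q\})$.
\end{lemma}
\begin{proof}
At most $2^j$ such lines are removed in the epoch. Any other such $b$ belongs to the final value $U_j^*$ of $U_j$. By Lemma~\ref{lem:subset}, it is a neighbor of $q$ on $E(U_j^*\cup\{q\})$, whether or not $q$ has been removed. Each active line $q$ has at most two neighbors there.
\end{proof}

\subsection{Envelope Tree}\label{sec:tree}

We represent all the envelopes $E_j$ in one structure, whose level $j$ cuts $E_j$ into $O(2^j)$ runs.

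\subsubsection{Details of the Envelope Tree}

The \emph{envelope tree} is an ordered forest with roots on level $0$ and leaves on level $H$. The leaves are all lines added so far, including removed ones, in order of decreasing slope with ties broken arbitrarily. Every other node has between one and seven children. Nodes have parent pointers, and each level is a doubly linked list.

A node is \emph{single} if it has exactly one leaf below it. A line is \emph{isolated on level $j$} if its ancestor on that level is single. It is then isolated on all deeper levels as well.

For a node $v$ on level $j$, let $K(v)$ be the sequence of lines below $v$ that are on $E_j$. They are consecutive on $E_j$. We call $v$ \emph{live} if $K(v)$ is nonempty. For $j\ge1$, we call $v$ \emph{open} if some line below it is on $E_{j-1}$, and \emph{closed} otherwise. We maintain two invariants.

\begin{enumerate}
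\item[(T1)] Every line added after operation $t_j$ is isolated on level $j$. In particular, the lines of $B_{j-1}$ are.
\item[(T2)] If a node $v$ on level $j\geq 1$ is open and not single, then the lines below $v$ that are on $E_{j-1}$ are exactly those of $K(v)$.
\end{enumerate}

The \emph{contribution} of an open node $w$ is its line if $w$ is single, and $K(w)$ otherwise. By (T2), $K(v)$ is the concatenation of the contributions of the open children of $v$.

Each node stores whether it is open, its line if it is single, and a rope for $K(v)$ if it is live. The rope is computed from the children in $O(1)$ time and has height at most $3(H-j)$. Each node also stores whether $K(v)$ contains a marked line. Changing a mark updates these bits along one path, and a marked line on $E_0$ is found by one descent.

The live nodes of level $j$ form a doubly linked list $M_j$. From a live node $v$ and its neighbors in $M_j$ we obtain in $O(1)$ time the chord of the run $K(v)$ of $E_j$.

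\subsubsection{Splitting and Isolating}

A node $v$ on level $j$ is \emph{split} between two of its children by replacing it with two adjacent nodes. We compute their ropes, and put those that are live in the place of $v$ in $M_j$. By (T2), a part is open exactly if $v$ was open and the part is live. A split takes $O(1)$ time and preserves (T1) and (T2). The ropes of the ancestors remain valid.

To \emph{isolate} a line $b$ on level $j$, we need the path from its ancestor on level $j$ down to its highest single ancestor. Going up this path, we split each non-single node directly before and after the child that leads to $b$, wherever there are further children. The resulting nodes have at most seven children. The parent on level $j-1$, if there is one, now has at most nine. If it has more than seven, we split it after its fourth child and continue in the same way towards the root. We call these last splits \emph{overflow splits}.

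Every non-single node on the path is split. So following the path and isolating $b$ takes $O(1)$ time plus $O(1)$ per split.

\subsubsection{Pieces}

For $0\le i<H$, the list $M_{i+1}$ is partitioned into runs called \emph{pieces}. A piece is always created from one live node $w$, and its lines are those of $K(w)$. When one of its nodes is split, the live parts stay in the piece, so its lines do not change. Every live node points to its piece, and every piece points to one of its nodes.

The chords of the pieces form a chain $A_i\le E_{i+1}$. \emph{Merger $i$} stores the two chains $A_i$ and $E(B_i)$, and lasts for one epoch of level $i$. By (T1), every piece has the following property:
\begin{equation}\label{eq:slope}
\text{no line of $B_i$ has a slope strictly between the slopes of two lines of the piece.}
\end{equation}
The slope of the chord of a piece with several lines is strictly between those of its first and last line. Hence no segment of $A_i$ is collinear with one of $E(B_i)$.

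To \emph{refresh} a run of at most three pieces, one of which has a visible chord, we make each of their nodes a piece of its own. This raises $A_i$ or leaves it unchanged, and is done by one call to \op{Replace}.

A segment of $A_i$ is \emph{unresolved} if it is visible, its guard set is nonempty, and its piece has at least two lines. Between operations there will be no unresolved segments. The next lemma shows that the merger then gives exact information about $E_i$.

\begin{lemma}\label{lem:exact}
Suppose no segment of $A_i$ is unresolved. Then the lines on $E_i$ are exactly the lines of the visible segments of $E(B_i)$ and the lines of the pieces with visible chords. In particular, \textup{(T2)} holds on level $i+1$. Moreover, a refresh creates no unresolved segment.
\end{lemma}
\begin{proof}
Write $B=E(B_i)$, and consider a piece with chord $c$ and range $J$. If the piece has one line, then $\min(A_i,B)=E_i$ on $J$, and there is nothing to show over $J$. Assume it has several lines.

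If $c$ is hidden, then $B\le c\le E_{i+1}$ on $J$. No line of the piece is on $E_i$. Every segment of $B$ that meets the interior of $J$ is visible and contributes to $E_i$. Chords created by refreshing this piece lie on or above $c$ and are hidden.

If $c$ is visible, its guard set is empty, so $c<B$ in the interior of $J$. At both ends of $J$ we have $c=E_{i+1}$, so every $q\in B_i$ satisfies $q\ge E_{i+1}$ there. By \eqref{eq:slope}, $q-E_{i+1}$ is monotone on $J$. Hence $B\ge E_{i+1}$ on all of $J$. All lines of the piece are on $E_i$, and over $J$ no segment of $B$ is visible or contributes to $E_i$. A chord of several lines created by refreshing this piece is strictly below $E_{i+1}$ in the interior of its range, so its guard set is empty.

Finally, a non-single node on level $i+1$ has no line of $B_i$ below it, and if it is live it belongs to one piece. This gives (T2).
\end{proof}

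\subsubsection{Resolving}

The procedure $\op{Resolve}(i,Z)$ receives a list $Z$ of visible segments of merger $i$, sorted by slope, that contains all unresolved ones. It scans $Z$ from left to right and executes the following \emph{round} whenever it meets an unresolved segment $c$.

\begin{enumerate}
\item If the piece of $c$ consists of one node $w$, take a guard $q$ of $c$. Find a line $b\in K(w)$ that is a neighbor of $q$ on $E(U_{i+1}\cup\{q\})$, and isolate $b$ on level $i+1$.
\item Refresh the piece. Substitute the report of the merger for $c$ in $Z$, and resume the scan at that position.
\end{enumerate}

We show how to find $b$. Let $[x_1,x_2]$ be the range of $c$. The guard $q$ is on or below $c$ at one interior point and strictly above $c$ at another. So $q-c$ has strictly opposite signs at $x_1$ and $x_2$. By symmetry assume $q(x_1)<c(x_1)$. The concave function $E_{i+1}-q$ is then positive at $x_1$ and negative at $x_2$, and has exactly one zero in between. Let $b$ be the line of $E_{i+1}$ directly to the right of this zero. It is the right neighbor of $q$ on $E(U_{i+1}\cup\{q\})$.

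The line $b$ is also the first line of $K(w)$ whose right endpoint on $E_{i+1}$ is strictly below $q$. Starting at $w$, we therefore move to the first open child whose contribution ends strictly below $q$, until we reach a single node. A move takes $O(1)$ time: the vertex between two consecutive contributions is determined by their last and first lines, and the last open child needs no test. This gives the path required for isolating $b$.

In Step~2 the piece has at least two nodes, so every round increases the number of pieces. Hence the procedure terminates. The refresh changes the minimum of the two chains only where $c$ was visible, so $Z$ stays sorted. An empty guard set stays empty, so every newly unresolved segment is in the report. At the end, therefore, no segment is unresolved.

To \emph{open $Z$} means to declare open the nodes on level $i+1$ that correspond to $Z$. These are the nodes of its pieces and the single nodes of its lines from $B_i$. We obtain them from left to right in $O(1)$ time each.

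\subsubsection{Advancing the Clock}

Suppose the clock advances and $t_0,\dots,t_k$ change. We form $B_k$ as in Section~\ref{sec:log}, and discard the levels and the mergers $0,\dots,k$. In one scan of level $k+1$ we close all its nodes and give each line of $B_k$ a pointer to its node. Then we do the following for $i=k,k-1,\dots,0$.

\begin{enumerate}
\item Make every node of $M_{i+1}$ a piece and create merger $i$. Let $Z$ be its report.
\item Call $\op{Resolve}(i,Z)$ and open $Z$.
\item Build level $i$ by grouping the nodes of level $i+1$ in fours, with possibly fewer in the last group. The new nodes are closed for now. Compute their ropes and the list $M_i$.
\end{enumerate}

By Lemma~\ref{lem:exact}, the correct nodes are opened and (T2) holds. On the new levels (T1) is vacuous.

\subsubsection{Add}

We find the position of the new line $p$ among the leaves with an auxiliary balanced search tree. Going upwards, we split all common ancestors of its predecessor and its successor between these two leaves. At this position we insert a new path of single nodes from level $0$ down to $p$. The nodes are closed and not live, because $p$ is not yet in any $U_j$. This takes $O(H)$ time and establishes (T1) for $p$. Isolated lines stay isolated. Then we advance the clock.

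\subsubsection{Remove}

Let $p\in B_k$ be on $E_0$. By Lemma~\ref{lem:subset}, it is on $E_0,\dots,E_k$ and on $E(B_k)$. No other envelope changes. For $j\le k$, let $l_j$ and $r_j$ be the neighbors of $p$ on $E_j$. A neighbor that does not exist is simply left out below.

We first \emph{prepare} the removal. We isolate $p$ on level $0$, and for every $j\le k$ we isolate $l_j$ and $r_j$ on level $j$. The path to $l_j$ starts at the predecessor of $p$'s node in $M_j$ and follows last open children; $r_j$ is symmetric. Then, for every $i<k$, we refresh the pieces that contain $l_{i+1}$, $p$ and $r_{i+1}$. This is allowed, because by Lemma~\ref{lem:exact} the piece containing $p$ has a visible chord. Each of these three lines is now a piece by itself. No envelope has changed, and no segment is unresolved.

Next we execute the following \emph{stage} for $i=k,k-1,\dots,0$.

\begin{enumerate}
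\item If $i=k$, delete $p$ from $B_k$. In merger $k$, replace the segments of $p$ and its neighbors on $E(B_k)$ by the extended neighbors and the new segments between them.

If $i<k$, make a piece of each node that now lies between $l_{i+1}$ and $r_{i+1}$ in $M_{i+1}$. In $A_i$, replace the segments of $l_{i+1},p,r_{i+1}$ by the extended neighbors and the chords of the new pieces.
\item Let $Z$ be the report, omitting an extended neighbor if it was visible before. Call $\op{Resolve}(i,Z)$. Then open $Z$ and close $p$'s node on level $i+1$.
\item Recompute the ropes and mark bits of the parents of the nodes just opened or closed. In $M_i$, replace $p$'s node by the parents of the opened nodes.
\end{enumerate}
Finally we advance the clock.

The call in Step~1 is allowed: the segment of $p$ is visible, the neighbors only extend, and the new vertices lie on or above $p$. Applying Lemma~\ref{lem:exact} before and after the stage shows that the final list $Z$ represents exactly the lines that are new on $E_i$. Their slopes lie strictly between those of $l_i$ and $r_i$. Since $l_i$, $p$ and $r_i$ are isolated on level $i$, we obtain:
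\begin{equation}\label{eq:zone}
\text{on level $i$, $K(v)$ changes only for $p$'s node and for nodes that were not live.}
\end{equation}
All of these nodes lie between the nodes of $l_i$ and $r_i$. So Step~3 updates level $i$ correctly.

It remains to justify the splits made by \op{Resolve} in the middle of stage $i$. At that time the stored data describe the new envelopes $E_j$ for $j>i$ and the old ones for $j\le i$. Splitting relies only on (T2), and in this mixed state (T2) is in doubt only on level $i+1$. An open non-single node $w$ of that level was live before the removal. So $K(w)$ is unchanged, by \eqref{eq:zone} for the previous stage, or trivially if $i=k$. Thus (T2) holds in the mixed state as well.

\subsubsection{Analysis}

\begin{lemma}\label{lem:size}
Level $j$ never has more than $18\cdot2^j$ nodes.
\end{lemma}
\begin{proof}
Level $H$ has fewer than $2^H$ nodes. Let $j<H$, assume the claim for level $j+1$, and consider an epoch of level $j$. Neither level loses nodes during it. Let level $j+1$ have $m$ nodes when level $j$ is built and $m'$ at the end of the epoch. Level $j$ starts with $\lceil m/4\rceil$ nodes and gains nodes in three ways.

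First, adding a line, or isolating a line that is being removed, creates at most two nodes on level $j$. This gives at most $2\cdot2^j$ nodes.

Second, consider any other isolation of a line $b$ on a level $j'\le j$. Here $b$ is a neighbor of a line $q$ on $E(U_{j'}\cup\{q\})$. Either $q$ is being removed, or $q\in B_{j'-1}$ and so $q$ was added after operation $t_{j'}\ge t_j$. In both cases $q$ is active in our epoch. The isolation creates at most two nodes on level $j$, and none if $b$ is already isolated there. If it is not, then $b\in U_j$ by (T1). By Lemma~\ref{lem:subset}, $b$ is then a neighbor of $q$ on $E(U_j\cup\{q\})$. It stays isolated for the rest of the epoch. By Lemma~\ref{lem:few}, this gives at most $6\cdot2^j$ nodes.

Third, there are overflow splits. Consider the sum of $\max(0,\deg v-4)$ over the nodes $v$ of level $j$, where $\deg v$ is the number of children. It starts at zero and grows by at most one for each new node on level $j+1$. No split on level $j$ increases it, and an overflow split decreases it by four. So there are at most $(m'-m)/4$ overflow splits.

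The total is at most $m'/4+1+8\cdot2^j\le 9\cdot2^j+1+8\cdot2^j\le18\cdot2^j$.
\end{proof}

We claim that the work associated with level $i<H$ and merger $i$ is $O(2^i)$ per epoch of level $i$. By Lemma~\ref{lem:size}, this holds for building the level and for all splits on it. It also holds for the constant overhead per operation. Each step of a descent is charged to the split that it causes.

The number of pieces of $A_i$ is always $O(2^i)$, again by Lemma~\ref{lem:size}. It decreases by at most one per \op{Remove} and increases in every round of \op{Resolve}. So there are $O(2^i)$ rounds, and hence $O(2^i)$ calls to \op{Replace}. A call that passes $m$ new segments to $A_i$ changes the number of pieces by at least $m-3$. Thus $A_i$ receives $O(2^i)$ segments in total. The chain $E(B_i)$ receives each line of $B_i$ at most once, plus two extended neighbors per removal. By Theorem~\ref{thm:merger} the merger takes $O(2^i)$ time. This also bounds the total length of its reports, and so the time for scanning the lists $Z$.

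The remaining work is constant per node opened on level $i+1$. During the epoch the number of open nodes on that level is $O(2^i)$, and it decreases by at most one per \op{Remove}. So $O(2^i)$ nodes are opened, which proves the claim.

Level $i$ has at most $2^{H-i}$ epochs, so the total time is $O(H2^H)$. There are at most $18$ roots. Concatenating the ropes of the live ones gives a rope of height $O(H)$ for $E_0=E(U)$.

\subsubsection{Space Usage}

Level $i$, merger $i$ and the rope nodes made for level $i$ are created in $O(2^i)$ time per epoch. Apart from the current output, these rope nodes are referenced only from levels $0,\dots,i$. All those levels are discarded when the epoch ends, and we free the rope nodes then. The total space is $\sum_{i\le H}O(2^i)=O(2^H)$. This proves Theorem~\ref{thm:core}, given Theorem~\ref{thm:merger}.

\section{Geometry of Merging: Groups and Guards}\label{sec:geom}

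We now turn to the merger. Everything said about one of the chains $A$ and $B$ also applies with the two exchanged.

\subsection{The Certificate}

The segments of $A$ are partitioned into runs called \emph{groups}. A run is \emph{clear} if its chord $c$ has $\vis(c,B)=\emptyset$. Every run inside a clear run is clear, and all its segments are hidden. Some disjoint pairs of adjacent groups are designated as \emph{twins}, and the other groups are \emph{plain}. Between operations the following invariants hold.

\begin{enumerate}
\item[(M1)] Every group with more than one segment is clear.
\item[(M2)] Every group stores a guard set of its chord in the other chain.
\item[(M3)] The union of two twins is not clear.
\end{enumerate}

By (M1), a visible segment is a group by itself, so (M2) provides its guard set. The groups form a doubly linked list. Each group is linked to and from its first and last segment. Every segment has a doubly linked list of the groups that it guards. Since the chains only rise, a run that is not clear never becomes clear.

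\subsection{Properties of the Certificate}

One segment may guard many groups, but then almost all of them can be united.

\begin{lemma}\label{lem:unite}
Let a segment $g$ of $B$ guard two groups $G'$ and $G''$ of $A$. Every run strictly between $G'$ and $G''$ is clear and has guard set $\{g\}$. Among the groups strictly between them, only the first and the last can be twins.
\end{lemma}
\begin{proof}
We have $g\le A$ at some point of the range of $G'$ and at some point of the range of $G''$. Since $A-g$ is concave, $g\le A$ between these points. So $g$ is on or below the chord of every run in between. By (M3), two twins cannot both lie in between.
\end{proof}

For the next two lemmas, consider $\op{Replace}_B(R,L)$, which turns $B$ into $B'$. A group of $A$ is \emph{affected} if it has a guard in $R$. If a group with chord $c$ and guard set $\Gamma$ is not affected, then
\[
\vis(c,B')\subseteq\vis(c,\Gamma)=\vis(c,B)\subseteq\vis(c,B'),
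\]
so its certificate stays valid. An affected group can be repaired using few segments.

\begin{lemma}\label{lem:local}
Let $G$ be a group of $A$ with guard set $\Gamma$. Let $\Lambda_G$ consist of $\Gamma\setminus R$, the segments of $L$, and the at most two segments of $B$ adjacent to $R$. Then $\vis(c,\Lambda_G)=\vis(c,B')$ for the chord $c$ of every run inside $G$.
\end{lemma}
\begin{proof}
One inclusion follows from $\Lambda_G\subseteq B'$. For the other, let $x$ be interior to the range of $c$ with $B'(x)\le c(x)$. We need some $g\in\Lambda_G$ with $g(x)\le c(x)$. If $x$ is in the range of $R$, a segment of $L$ will do.

Otherwise $B(x)=B'(x)$. Let $c_G$ be the chord of $G$. Then $B(x)\le c_G(x)$, by (M1) if $G$ has several segments, and because $c=c_G$ if it has one. So some $g\in\Gamma$ has $g(x)\le c_G(x)\le c(x)$. If $g\in R$, take instead the segment adjacent to $R$ on the side of $x$. By concavity of $B$, its value at $x$ is at most $g(x)$.
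\end{proof}

\begin{lemma}\label{lem:new}
Suppose each segment of $R$ is a group by itself. Let $\Delta$ consist of the guards of these groups, together with the segments in affected groups of $A$ that are visible with respect to $B'$. Then $\vis(s,\Delta)=\vis(s,A)$ for every $s\in L$.
\end{lemma}
\begin{proof}
Let $x$ be interior to the range of $s$ with $A(x)\le s(x)$. We need some $g\in\Delta$ with $g(x)\le s(x)$. The function $A-s$ is concave and vanishes on no interval, so it is negative at points arbitrarily close to $x$. As the minimum of the lines of $\Delta$ is continuous, we may assume that $A(x)<s(x)$ and that no chain has a vertex at $x$.

If $A(x)\le B(x)$, the segment of $R$ at $x$ has a guard $g$ with $g(x)\le B(x)\le s(x)$. Otherwise $B(x)<A(x)<B'(x)$. The segment $g$ of $A$ at $x$ is then visible at $x$ after the operation but not before. Its group must be affected, so $g\in\Delta$.
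\end{proof}

\section{Helper Data Structure: Suspended Searches}\label{sec:search}

A group that stops being clear has to be cut. Any cut is geometrically correct, and the choice matters only for the running time. We let a finger search make the choice and, as in \cite[Section~6.2]{BJ}, suspend the search until it is needed again.

The segments of each chain are the leaves of a level-linked $(2,4)$-tree. Inserting or deleting a leaf at a known position takes amortized $O(1)$ time \cite{HM}. The tree has bounded in-degree, so it can be made partially persistent, with amortized $O(1)$ time and space per modification and $O(1)$ time per access step \cite{DSST}. Each search works in the version of the tree in which it was started.

A \emph{search} in a group $G$ looks for an unknown target segment $e\in G$. It asks questions of the form ``is $e$ to the left or to the right of this vertex?''

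\begin{lemma}\label{lem:finger}
There is a deterministic search that identifies any target $e\in G$ in $O(\log^2(d+2))$ time, where $d$ is the smaller of the numbers of segments of $G$ on the two sides of $e$.
\end{lemma}
\begin{proof}
For $h=0,1,\dots$, let $v$ be the ancestor of height $h$ of the first segment of $G$, and let $v'$ be the next node on its level. Ask about the right end of the last segment below $v'$. Stop when $e$ is to the left of it or $v'$ does not exist, and then descend to $e$ from $v$ or $v'$. A node of height $h$ has at least $2^h$ leaves. So if $d$ segments of $G$ precede $e$, the search reaches height $O(\log(d+2))$ and asks $O(\log(d+2))$ questions. The vertex for each question is found by walking down to a leaf. Alternate the steps of this search with those of its mirror image.
\end{proof}

The operation $\op{Cut}(G)$ divides a group with at least two segments into two groups.

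\begin{itemize}
\item If $G$ is plain, start a new search in $G$.
\item If $G$ is a twin, a suspended search is stored with the pair. Its pending question concerns the vertex between the two twins. Answer that the target is on the side of $G$, and make the other twin plain.
\end{itemize}

In both cases, the segments consistent with the answers so far are those of $G$. We run the search until it asks about an inner vertex of $G$. This must happen, since it cannot otherwise tell the segments of $G$ apart. All other questions are answered by comparing $x$-coordinates with the range of $G$. We cut $G$ at this vertex, declare the two parts twins, and store the suspended search with them.

A search \emph{ends} when one of its twins consists of one segment and this segment is replaced. The other twin, if it survives, becomes plain. Searches end in no other way. A segment is only replaced when it is a group by itself, so the twins of a search that has not ended consist of the same segments as in its version of the tree.

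\section{Algorithm Replace}\label{sec:replace}

\op{Create} makes every segment a plain group. It finds all guard sets by one simultaneous scan of the two chains. For each segment, it considers the segments of the other chain that overlap its range, keeps those that give the shortest prefix and the shortest suffix, and drops redundant ones. We call this a \emph{guard scan}. It takes linear time.

\subsection{The Algorithm}

$\op{Replace}_B(R,L)$ has four steps.

\smallskip\noindent\emph{Step 1: Separate $R$.}
While a segment of $R$ lies in a group with several segments, cut that group. Both parts are clear, and each takes its guard set from that of the whole. The groups in question are within two places of the group of a visible segment of $R$, so they are found in $O(1)$ time.

\smallskip\noindent\emph{Step 2: Unite groups of $A$.}
For each $g\in R$ in turn, find the leftmost and the rightmost group that it guards, if any. Unite the plain groups strictly between them into one plain group with guard set $\{g\}$. By Lemma~\ref{lem:unite}, these groups are consecutive and their union is clear. Now $g$ guards at most five groups, and treating the rest of $R$ does not increase this number. So at most $15$ groups are affected. The step takes $O(1)$ time plus $O(1)$ per group eliminated.

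\smallskip\noindent\emph{Step 3: Repair the affected groups.}
For each affected group $G$, compute the lower envelope $\lambda$ of the lines of $\Lambda_G$. This takes $O(|L|)$ time, since $L$ is sorted. By Lemma~\ref{lem:local}, we may use $\lambda$ in place of $B'$ for all runs inside $G$.

Sweep the range of $G$ from left to right. Let $G'$ be the group directly to the right of the sweep position. Consider the interval from the sweep position to the next vertex of $\lambda$ or the end of $G'$, whichever comes first. If $G'$ has several segments and its chord is strictly below $\lambda$ somewhere in this interval, cut $G'$. Otherwise advance to the end of the interval.

A cut only raises chords, so the sweep never has to go back. At its end, all parts of $G$ with several segments are clear. A guard scan against $\lambda$ gives guard sets for all parts. The step takes $O(|L|+m)$ time apart from the searches, where $m$ is the number of cuts in it.

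\smallskip\noindent\emph{Step 4: Install $L$.}
The set $\Delta$ of Lemma~\ref{lem:new} has $O(1+m)$ segments and is a union of $O(1)$ sorted lists. Compute its lower envelope. Remove $R$, which ends the searches that have a twin in $R$. Insert the segments of $L$ as plain groups, and find their guard sets by a guard scan against this envelope. The report is obtained by merging $O(1)$ sorted lists from Steps 3 and~4. The step takes amortized $O(|L|+m)$ time.

\smallskip
Invariants (M1) and (M2) now hold by construction. For (M3), note that Step~3 only cuts groups that are not clear with respect to $B'$. Step~1 does cut clear groups. However, every pair of twins that it creates and leaves in place contains a segment of $R$, and this segment is then one of the two twins. Such a pair is dissolved in Step~4.

\subsection{Analysis}

Groups arise only from new segments and from cuts, and this pays for the groups eliminated in Step~2. Every cut uses at least one step of a search. So the total time is $O(N)$ plus the time spent in searches. We bound the latter for each chain separately.

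\begin{lemma}\label{lem:apart}
Suppose that segments $e$ and $e'$ of $B$ lie outside $R$, on opposite sides of it, in a call $\op{Replace}_B(R,L)$. Then they never again belong to a common group.
\end{lemma}
\begin{proof}
Since $R$ contains a visible segment, there is an $x$ between $e$ and $e'$ with $B(x)<A(x)$ before the call. The chord of any later run containing $e$ and $e'$ passes on or below both segments. By concavity, its value at $x$ is at most this old value $B(x)$. As $A$ only rises, the run is not clear. Directly after the call, $e$ and $e'$ are in different groups. Groups are united only in Step~2, and the result is always clear.
\end{proof}

For $D\ge2$, call two segments of a chain a \emph{$D$-pair} if at some moment they belong to a common group and their positions in the chain differ by $D$.

\begin{lemma}\label{lem:pairs}
For every $D\geq 2$ there are at most $2N$ $D$-pairs.
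\end{lemma}
\begin{proof}
Consider the period from the creation of the younger segment of the pair to the moment in the definition. By Lemma~\ref{lem:apart}, nothing between the two segments is replaced in this period. So their positions already differed by $D$ at its start. When a segment is created, at most two segments are at distance $D$ from it.
\end{proof}

\begin{lemma}\label{lem:searches}
All searches together take $O(N)$ time.
\end{lemma}
\begin{proof}
We assign a target $e_\sigma$ to each search $\sigma$ in hindsight. If $\sigma$ ends, let $e_\sigma$ be a segment whose replacement ends it. Otherwise let $e_\sigma$ be any segment of its last pair of twins. The successive pairs of twins of a search are nested, and Step~2 does not touch twins. Hence:
\begin{equation}\label{eq:twin}
\text{from the first cut of $\sigma$ on, $e_\sigma$ lies in a twin of $\sigma$ for as long as $e_\sigma$ exists.}
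\end{equation}
Let $G_\sigma$ be the group in which $\sigma$ started. Let $d_\sigma$ be the smaller of the numbers of segments of $G_\sigma$ on the two sides of $e_\sigma$. All answers given to $\sigma$ are correct for the target $e_\sigma$. By Lemma~\ref{lem:finger}, $\sigma$ takes $O(\log^2(d_\sigma+2))$ time.

A search starts in a plain group. So by \eqref{eq:twin}, $e_\sigma\notin G_\tau$ for every search $\tau$ that starts after $\sigma$. In particular the targets are distinct, and there are at most $N$ searches.

Now fix $D\ge2$. If $d_\sigma\ge D$, then $G_\sigma$ contains $D-1$ different $D$-pairs that have $e_\sigma$ strictly between their two segments. Charge these pairs to $\sigma$. Suppose one of them is also charged to a later search $\tau$, so that both its segments lie in $G_\tau$. By Lemma~\ref{lem:apart}, $e_\sigma$ has not been replaced when $\tau$ starts. But then $e_\sigma\in G_\tau$, a contradiction. So no $D$-pair is charged twice. By Lemma~\ref{lem:pairs}, at most $2N/(D-1)$ searches have $d_\sigma\ge D$. Taking $D=2,4,8,\dots$ gives
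\[
\sum_\sigma\log^2(d_\sigma+2)
=O\Bigl(N+\sum_{j\ge1}\frac{j^2N}{2^j-1}\Bigr)=O(N).\qedhere
\]
\end{proof}

The merger therefore takes $O(N)$ time, and hence $O(N)$ space. This proves Theorem~\ref{thm:merger} and completes the proof of Theorem~\ref{thm:main}.

\section{Open Problems}\label{sec:open}

The question from \cite{BJ} of worst-case $O(\log n)$ updates remains open. Our construction relies on amortization in an essential way, since one deletion can bring many lines onto the envelope of a block for the first time.

It would also be of interest to know whether the approach helps on the word RAM with integer coordinates, where the algebraic lower bound does not apply. Finally, Lemma~\ref{lem:few} uses that a line has only two neighbors on an envelope. We do not know a substitute for it in three dimensions.

\end{document}
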